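\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=29mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\PP{\mathbb P}\def\EE{\mathbb E}
\def\Var{\mathrm{Var}}\def\Ent{\mathrm{Ent}}\def\Cov{\mathrm{Cov}}
\def\one{\mathbf 1}\def\ep{\varepsilon}\def\cL{\mathcal L}\def\cC{\mathcal C}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title[Restricted hypercontractivity and longest chains]{Restricted hypercontractivity and the longest chain among random points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension $d\ge2$, the longest increasing chain among $n$ uniform points of $[0,1]^d$ has length $c_dn^{1/d}+O(n^{\chi/d})$, with exponential tails, for some $\chi=\chi_d<1/2$. For $d\ge3$, this improves by a power the bounds of Bollob\'as--Brightwell and Talagrand, which have $\chi=1/2$. The proof extends restricted hypercontractivity on the Poisson space to a dynamics that resamples large blocks, and applies the resulting $L^1$-$L^2$ inequality at every scale. We also deduce that longest chains wander with an exponent smaller than $3/4$.
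\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the fluctuations of the longest increasing chain among random points of a cube. We show that they are smaller, by a power of the number of points, than the bound supplied by concentration of measure. Our tool is a version of the \emph{restricted hypercontractivity} found by Nourdin, Peccati and Yang \cite{NPY} on the Poisson space, together with the $L^1$-$L^2$ inequality that comes with it. One use of such an inequality saves a logarithm. We will use it at every scale, and this saves a power.

We first review the estimates against which the result should be measured. Throughout, $d\ge2$ is fixed, $\norm X_s=(\EE|X|^s)^{1/s}$, and $\norm X_\psi=\inf\{r>0:\EE e^{|X|/r}\le2\}$.

\subsection{Some estimates for longest chains}

Order $\RR^d$ coordinatewise, and let $H_n$ be the largest size of a chain (a totally ordered subset) among $n$ independent uniform points of $[0,1]^d$. For $d=2$, this is Ulam's longest increasing subsequence. The study of general $d$ goes back to Steele \cite{St}.

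\begin{fact}[See \cite{BW,BB,T95}]\label{f:known}
There is $c_d\in(0,\infty)$ such that $H_n/n^{1/d}\to c_d$ in probability. Moreover $\Var(H_n)=O(n^{1/d})$, and $|\EE H_n-c_dn^{1/d}|$ is at most $n^{1/(2d)}$ times a power of $\log n$.
\end{fact}

Thus a chain of length about $\tau=n^{1/d}$ fluctuates by at most $\tau^{1/2}$. For $d=2$ the true order is $\tau^{1/3}$, by the exact solution of Baik, Deift and Johansson \cite{BDJ}. No exact solution is available for $d\ge3$ and, to our knowledge, the exponent $1/2$ has not been lowered in any such dimension.

The same obstacle is familiar in first and last passage percolation. Benjamini, Kalai and Schramm \cite{BKS} used Talagrand's $L^1$-$L^2$ inequality \cite{T94} to reduce the variance bound from $\tau$ to $\tau/\log\tau$, and their method has been carried to many models \cite{DHS,G,BDG}. The work closest to ours is that of Basu, Sidoravicius and Sly \cite{BSS2,BSS3}. They reach $\tau^{1-\ep}$ for a class of rotationally invariant first passage models in the plane, by establishing disorder chaos at many scales. We know of no such bound for a Euclidean growth model of this kind in dimension three or higher.

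\subsection{Basic inequalities for Poisson measures}

Let $\eta$ be a Poisson measure with intensity $\lambda$. Its Ornstein--Uhlenbeck semigroup $(P^{\rm OU}_t)$ is not hypercontractive, but it becomes so on a subclass.

\begin{fact}[See \cite{NPY}]\label{f:npy}
If $G\ge0$ and $G(\eta+\delta_x)\le G(\eta)$ for all $x$, then $\norm{P^{\rm OU}_tG}_{1+(p-1)e^t}\le\norm G_p$ for $p>1$ and $t\ge0$.
\end{fact}

The mechanism is as follows. Wu's modified logarithmic Sobolev inequality \cite{W} differs from a genuine one only through the ratio $G(\eta+\delta_x)/G(\eta)$. Hypercontractivity therefore holds on a class which keeps this ratio bounded and is preserved by the semigroup. Applied to the differences of a functional, it gives an $L^1$-$L^2$ bound.

We need this mechanism with blocks in place of points. Partition the space into finitely many blocks $B$, let $\EE_B$ integrate out the restriction of $\eta$ to $B$, and put
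\[
D_B=I-\EE_B,\qquad P_t=\exp\Big(-t\sum_BD_B\Big)=\prod_B\big(e^{-t}I+(1-e^{-t})\EE_B\big).
\]
For $\Lambda\ge1$, let $\cC_\Lambda$ be the class of bounded functionals $G\ge0$ such that $G\le\Lambda\,\EE_BG$ for every block $B$.

\subsection{Main results}

The first two statements are our tools. Their constants do not depend on the intensity of the blocks.

\begin{theorem}[Restricted hypercontractivity]\label{t:hyper}
If $G\in\cC_\Lambda$ and $t\ge0$, then $\norm{P_tG}_2\le\norm G_p$ with $p=1+e^{-t/\Lambda^2}$.
\end{theorem}

\begin{theorem}[$L^1$-$L^2$ bound]\label{t:tal}
Let $F$ be bounded, with $|D_BF|\in\cC_\Lambda$ for every $B$. If $\sum_B\norm{D_BF}_2^2\le\alpha$ and $\sum_B\norm{D_BF}_1^2\le\beta$, where $0<\beta<\alpha$, then
\[
\Var(F)\le\frac{7\Lambda^2\alpha}{\log(\alpha/\beta)}.
\]
\end{theorem}

Now let $\eta$ have Lebesgue intensity on $\RR^d$, and let $L[\tau]$ be the largest size of a chain of $\eta$ in $[0,\tau]^d$. Our principal result is the following.

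\begin{theorem}[The fluctuation exponent is smaller than $1/2$]\label{t:main}
For every $d\ge2$ there are $\chi<1/2$ and $C<\infty$ such that, for all $\tau\ge1$, $n\ge1$ and $u\ge0$,
\begin{align}
\PP\big(|L[\tau]-c_d\tau|>u\tau^\chi\big)&\le2e^{-u/C},\label{e:main}\\
\PP\big(|H_n-c_dn^{1/d}|>un^{\chi/d}\big)&\le4e^{-u/C}.\label{e:main2}
\end{align}
In particular, $\Var(H_n)=O(n^{2\chi/d})$ and $\EE H_n=c_dn^{1/d}+O(n^{\chi/d})$.
\end{theorem}

\begin{remark}
(a) The proof is by contradiction and gives no numerical value of $\chi$.

(b) The estimate \eqref{e:main} also holds, with other constants, for the causal order of Minkowski space, where the longest chain serves as a discrete proper time \cite{BG}. See Remark \ref{r:causal}.

(c) Section \ref{s:trans} contains a consequence for the shape of longest chains.
\end{remark}

\subsection{Two examples}\label{ss:ex}

\subsubsection{Non-increasing functionals} If $G\ge0$ is bounded and non-increasing, then $\EE_BG\ge e^{-\lambda(B)}G$. Hence $G\in\cC_\Lambda$ with $\Lambda=\max_Be^{\lambda(B)}$. As the blocks shrink, $\Lambda\to1$, and the exponent in Theorem \ref{t:hyper} tends to the one in Fact \ref{f:npy}.

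\subsubsection{Functionals of types} Attach to each block a \emph{type} $\zeta_B$, which is a function of $\eta|_B$ whose values all have probability at least $1/\Lambda$. Every non-negative function of $\zeta=(\zeta_B)$ belongs to $\cC_\Lambda$. On this subclass, hypercontractivity also follows from the classical theory of finite alphabets \cite{DS}.

This is the example we shall use. The length of the longest chain is not a function of types, so we project it onto such functions. The key point is that, at any scale, a bounded number of types leaves only a small part of the variance unexplained.

\subsection{Sources of the method}

The proofs of Theorems \ref{t:hyper} and \ref{t:tal} follow \cite{NPY} and \cite{CEL}. For finite Markov chains, a similar use of bounded ratios appears in \cite{STY}. Working at a scale where the fluctuations set a record is an idea of \cite{BSS2}, and estimates like those of Section \ref{ss:scale} appear, for $d=2$, in \cite{BSS1}. Lemma \ref{l:animal} is a bound for greedy lattice animals \cite{CGGK}. Averaging over translations comes from \cite{BKS,AZ}, and bounding the mean through the fluctuations from \cite{BB,A}.

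\section{Longest chains in a Poisson measure: basic definitions and results}\label{s:def}

Write $c=c_d$ and $\one=(1,\dots,1)$. Constants $C,c_0,c_1,\dots$ are positive and depend only on $d$, while $C_s$ may also depend on $s$. The values of $C$ and $C_s$ can change from line to line.

The \emph{time} $t(x)$ of $x\in\RR^d$ is the average of its coordinates. We identify the hyperplane $\{t=0\}$ isometrically with $\RR^{d-1}$, and call its elements \emph{transversal}. For $x\ge0$ put $\tau(x)=(x_1\cdots x_d)^{1/d}\le t(x)$.

For $u\le v$, let $L(u,v)$ be the largest size of a chain of $\eta$ in $\{x:u\le x\le v,\ x\ne v\}$. Put $L(u,v)=-\infty$ if $u\not\le v$. A \emph{geodesic} from $u$ to $v$ is the polygonal line through $u$, the points of a longest chain, and $v$. We have
\[
L(u,v)\ge L(u,z)+L(z,v),
\]
with equality when $z$ lies on a geodesic from $u$ to $v$.

A \emph{direction} is a vector $\theta=\one+y$ with $y$ transversal and $|y|\le1/2$. Let $\varphi_\theta$ be the differential of $\tau$ at $\theta$, a linear form. Note that $\varphi_\one=t$.

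\begin{fact}\label{f:basic}
{\rm(a)} For $u\le v$, $L(u,v)$ has the law of $L[\tau(v-u)]$.

{\rm(b)} $L[\tau]/\tau\to c$ in probability, $\EE L[\tau]\le c\tau$, and $\PP(L[\tau]\ge k)\le(C\tau/k)^{dk}$ for integers $k\ge1$.

{\rm(c)} Let $\theta$ be a direction, $s>0$, $y$ transversal and $x=s\theta+y$. If $|y|\le s/2$, then $x\ge0$. Whenever $x\ge0$,
\begin{equation}\label{e:curv}
c_1|y|^2/s\le\varphi_\theta(x)-\tau(x)\le C|y|^2/s.
\end{equation}
Also, $|\nabla_y\tau(s\one+y)|\le C|y|/s$ for $|y|\le s/2$.
\end{fact}

Here (a) follows from invariance under translations and diagonal maps of determinant one. Part (b) follows from superadditivity and from counting chains of size $k$. For (c), take $s=1$ by homogeneity. On the simplex $\{x\ge0,\ t(x)=1\}$ the function $\tau$ is concave, and in the interior it is smooth with negative definite Hessian. The bounds follow by compactness.

By (b), the variables $L[\tau]/\tau$, $\tau\ge1$, have uniformly bounded exponential moments of every order. Hence
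\begin{equation}\label{e:lln}
\norm{L[\tau]-c\tau}_\psi=o(\tau),\qquad\tau\to\infty.
\end{equation}
We will often use that the maximum of $N$ variables of $\psi$-norm at most $1$ has $\psi$-norm at most $C\log(2N)$.

\begin{remark}\label{r:causal}
The proof of \eqref{e:main} uses nothing else about the order. For the light cone $\{(t,y):|y|\le t\}$, replace $\one$ by $(1,0)$, put $\tau=(t^2-|y|^2)^{1/2}$, and define $L[\tau]=L(0,\tau\one)$. Then (a) is Lorentz invariance, (c) has the same proof, and the tail bound in (b) holds because the light cone lies in a linear image of the orthant.
\end{remark}

\section{Proofs}

\subsection{Entropy estimates}

\begin{lemma}\label{l:ent}
If $G\in\cC_\Lambda$ is bounded away from zero and $1<q\le2$, then
\[
\Ent(G^q)\le\frac{\Lambda^2q^2}{q-1}\sum_B\EE[G^{q-1}D_BG].
\]
\end{lemma}

\begin{proof}
For $a,b>0$ and $m=\max(a,b)$, the quantity $|a^q-b^q|$ is bounded both by $q|a-b|m^{q-1}$ and by $\frac q{q-1}|a^{q-1}-b^{q-1}|m$. Multiplying gives the inequality of \cite[Lemma 3.1]{NPY}:
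\[
(a^q-b^q)^2\le\frac{q^2}{q-1}(a-b)(a^{q-1}-b^{q-1})\,m^q.
\]
Let $a,b$ be the values of $G$ at two independent samples of the block $B$, the other blocks being fixed. Then $m^q\le(\Lambda\EE_BG)^q\le\Lambda^2\EE_BG^q$. Using also $\log x\le x-1$, we get
\[
\Ent_B(G^q)\le\frac{\Var_B(G^q)}{\EE_BG^q}\le\frac{\Lambda^2q^2}{q-1}\Cov_B(G^{q-1},G).
\]
The claim follows from the tensorization inequality $\Ent\le\sum_B\EE\,\Ent_B$.
\end{proof}

\subsection{Proof of Theorem \ref{t:hyper}}

By adding a small constant, we may assume that $G$ is bounded away from zero. The operator $P_s$ preserves positivity and commutes with each $\EE_B$, so $G_s=P_sG$ belongs to $\cC_\Lambda$. For $0\le s\le t$ put $q=1+(p-1)e^{s/\Lambda^2}\le2$. Then $q'=(q-1)/\Lambda^2$, and
\[
\EE[G_s^q]\,\frac d{ds}\log\norm{G_s}_q=\frac{q'}{q^2}\Ent(G_s^q)-\sum_B\EE[G_s^{q-1}D_BG_s]\le0
\]
by Lemma \ref{l:ent}. Compare $s=0$ with $s=t$. \qed

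\subsection{Proof of Theorem \ref{t:tal}}

The Efron--Stein inequality gives $\Var(P_1F)\le e^{-2}\Var(F)$. Hence
\[
(1-e^{-2})\Var(F)\le\Var(F)-\Var(P_1F)=2\int_0^1\sum_B\norm{P_tD_BF}_2^2\,dt.
\]
Theorem \ref{t:hyper} applied to $|D_BF|$, followed by interpolation, gives
\[
\norm{P_tD_BF}_2\le\norm{D_BF}_1^\vartheta\norm{D_BF}_2^{1-\vartheta},\qquad\vartheta=\tanh\frac t{2\Lambda^2}\ge\frac t{3\Lambda^2}.
\]
By H\"older's inequality the integrand is at most $\alpha(\beta/\alpha)^{t/(3\Lambda^2)}$. Integrating proves the theorem. \qed

\subsection{Estimates at a single scale}\label{ss:scale}

In this subsection we fix $A\ge1$, $\chi\in[1/4,1/2]$ and $T$, write $\sigma(h)=Ah^\chi$, and assume that
\begin{equation}\label{H}
\norm{L[\tau]-c\tau}_\psi\le\sigma(h)\quad\text{whenever }1\le h\le T\text{ and }0\le\tau\le h.\tag{H}
\end{equation}
No constant will depend on $A$, $\chi$ or $T$. Call $\ell\in[1,T/2]$ \emph{admissible} if $\sigma(\ell)\le c_0\ell$, where $c_0$ is sufficiently small. For such an $\ell$, write
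\[
\sigma=\sigma(\ell),\qquad w=w(\ell)=\sqrt{\ell\sigma(\ell)}.
\]
Thus a transversal displacement $w$ in time $\ell$ costs about $\sigma$ in \eqref{e:curv}. For a direction $\theta$, put
\[
\cL(u,v)=L(u,v)-c\varphi_\theta(v-u),\qquad\Pi=\{s\theta+y:0\le s\le\ell,\ |y|\le d\cdot w\},
\]
with $y$ transversal. Like $L$, the function $\cL$ is superadditive.

\begin{lemma}\label{l:chain}
Both $\sup_{u\in\Pi}(-\cL(-\ell\theta/2,u))_+$ and $\sup_{u\in\Pi}(-\cL(u,3\ell\theta/2))_+$ have $\psi$-norm at most $C\sigma$.
\end{lemma}

\begin{proof}
We treat the first variable, the second being symmetric. Let $h_k=2^{-k}\ell$, and choose $m$ with $1\le h_m<2$. Given $u=s\theta+y\in\Pi$, put $u_1=-\ell\theta/2$. For $2\le k\le m$ put $u_k=s_k\theta+y_k$, where $s_k=h_k(\lfloor s/h_k\rfloor-1)$ and $y_k$ is a point of $2^{-k}w\ZZ^{d-1}$ nearest to $y$.

We have $u_{k+1}-u_k=s'\theta+y'$ with $h_k/2\le s'\le3h_k$ and $|y'|\le C2^{-k}w$. Since $c_0$ is small, $u_k\le u_{k+1}$, and similarly $u_m\le u$. By \eqref{e:curv} and \eqref{H},
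\[
\norm{\cL(u_k,u_{k+1})}_\psi\le C2^{-k}\sigma+\sigma(3h_k)\le C2^{-k/4}\sigma.
\]
As $u$ varies, the pair $(u_k,u_{k+1})$ takes at most $C2^{dk}$ values. The maximum of $|\cL|$ over these pairs has $\psi$-norm at most $Ck2^{-k/4}\sigma$, which is summable in $k$. Finally $\cL(u_m,u)\ge-C\ge-C\sigma$, because $L(u_m,u)\ge0$ and $|u-u_m|\le C$. Superadditivity concludes the proof.
\end{proof}

Define \emph{slabs} $S_i=\{(i-1)\ell\le t<i\ell\}$ and \emph{boxes} $Q_i(a)=i\ell\one+w(a+[0,1)^{d-1})$, for $a\in\ZZ^{d-1}$. An \emph{edge} is a triple $(i,a,b)$, and its \emph{pairs} are the elements $(u,v)$ of $Q_{i-1}(a)\times Q_i(b)$. The edge is \emph{moderate} if $w|a-b|\le\ell/2$. Its \emph{axis} is the segment from $(i-1)\ell\one+wa$ to $i\ell\one+wb$.

\begin{lemma}\label{l:edge}
For every edge there is a variable $\xi=\xi_i(a,b)\ge1$, depending only on $\eta|_{S_i}$ and with $\norm\xi_\psi\le C_1$, such that every pair $(u,v)$ of the edge satisfies
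\begin{equation}\label{e:i}
L(u,v)\le c\ell+\sigma(\xi-c_2|a-b|^2).
\end{equation}
If the edge is moderate, then also
\begin{equation}\label{e:ii}
|L(u,v)-c\tau(v-u)|\le\sigma\xi,
\end{equation}
and every geodesic from $u$ to $v$ is, at each time, within distance $w\sqrt\xi$ of the axis.
\end{lemma}

\begin{proof}
Let $\xi$ be the least number $\ge1$ with these properties. It depends only on $\eta|_{S_i}$, so we only need to bound it. We take $i=1$.

Fix a direction $\theta$, a transversal $x$ and $r\in\ZZ^{d-1}$. Put $o=x-\ell\theta/2$ and $o'=x+wr+3\ell\theta/2$. If $u\in x+\Pi$, $v\in x+wr+\Pi$ and $u\le v$, then $o\le u\le v\le o'$ and
\[
\cL(u,v)\le\cL(o,o')-\cL(o,u)-\cL(v,o').
\]
Apply \eqref{e:curv} and \eqref{H} to the first term and Lemma \ref{l:chain} to the other two. With $c_2=cc_1/2$, we obtain
\begin{equation}\label{e:ext}
\sup_{u\in x+\Pi,\ v\in x+wr+\Pi}\cL(u,v)\le\sigma\big(Y(x,r)-c_2|r|^2\big),
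\end{equation}
where $Y(x,r)\ge0$ and $\norm{Y(x,r)}_\psi\le C$. The choice $\theta=\one$, $x=wa$, $r=b-a$ gives \eqref{e:i}.

For a moderate edge take $\theta=\one+w(b-a)/\ell$ and $x=wa$. Its pairs have both points in $x+\Pi$. Passing through $x+\ell\theta/2$ and using Lemma \ref{l:chain} twice, we find that all pairs satisfy $\cL(u,v)\ge-\sigma Y_0$, with $\norm{Y_0}_\psi\le C$. Together with \eqref{e:ext} for $r=0$ and with \eqref{e:curv}, this gives \eqref{e:ii}.

Finally, let $z$ lie on a geodesic from $u$ to $v$, and choose $r$ with $z\in x+wr+\Pi$. Since $\cL(u,v)=\cL(u,z)+\cL(z,v)$, \eqref{e:ext} gives
\[
c_2|r|^2\le Y_0+\sup_{r'}\big(Y(x,r')+Y(x+wr',-r')-c_2|r'|^2\big).
\]
The right side has bounded $\psi$-norm, by a union bound over $r'$. The distance from $z$ to the axis at time $t(z)$ is at most $w(|r|+d)$.
\end{proof}

\begin{lemma}[Continuity]\label{l:cont}
For $\ep>0$ and $R\ge1$ there are $\delta,\delta'>0$, depending only on $d,\ep,R$, with the following property. If $\ell$ is admissible and $\sigma\le\delta'\ell$, then with probability at least $1-\ep$,
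\[
|L(u,v)-L(u',v')|\le\ep\sigma
\]
for all $u,u'\in\{t=0\}$ and $v,v'\in\{t=\ell\}$ within distance $Rw$ of the diagonal such that $|u-u'|\le\delta w$ and $|v-v'|\le\delta w$.
\end{lemma}

\begin{proof}
We choose $R'$, $h$, $\delta$ and $\delta'$ in this order. By Lemma \ref{l:edge} there is $R'\ge R$ such that, with probability at least $1-\ep/2$, all geodesics between such points stay within $R'w$ of the diagonal.

Let $h<1/4$, and apply \eqref{e:ii} at scale $h\ell$ to the time intervals $[0,h\ell]$ and $[(1-h)\ell,\ell]$. Since $w(h\ell)\ge hw$, at most $(CR'/h)^{2d}$ edges have a pair within $R'w$ of the diagonal. For small $\delta'$, the scale $h\ell$ is admissible and these edges are moderate. So, with probability at least $1-\ep/2$, their pairs all satisfy
\[
|L-c\tau|\le Ch^{1/4}\sigma\log\big(CR'/(h\ep)\big)\le\ep\sigma/8,
\]
provided that $h$ is small.

On both events, let a geodesic from $u$ to $v$ pass through $x$ at time $h\ell$ and through $x'$ at time $(1-h)\ell$. Then
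\begin{align*}
L(u,v)-L(u',v')&\le L(u,x)-L(u',x)+L(x',v)-L(x',v')\\
&\le\ep\sigma/2+C\,\frac{R'w}{h\ell}\,\delta w,
\end{align*}
by the gradient bound in Fact \ref{f:basic}(c). As $w^2=\ell\sigma$, this is at most $\ep\sigma$ for small $\delta$. The roles of the two pairs can be exchanged.
\end{proof}

A \emph{path} of length $M$ is a sequence $\gamma=(a_0=0,a_1,\dots,a_M)$ in $\ZZ^{d-1}$. Its \emph{energy} is $W(\gamma)=\sum_{i=1}^M(1+|a_i-a_{i-1}|^2)$. For variables indexed by edges, we write $X_i(\gamma)=X_i(a_{i-1},a_i)$.

\begin{lemma}\label{l:animal}
Let $s\ge4d$. Suppose that $X_i(a,b)\ge0$, that $\norm{X_i(a,b)}_s\le x$, and that the families $X_i(\cdot,\cdot)$ are independent for different $i$. Then, for every $M$,
\[
\Big\lVert\sup_\gamma\frac1{W(\gamma)}\sum_{i=1}^MX_i(\gamma)\Big\rVert_s\le Cx.
\]
\end{lemma}

\begin{proof}
Let $k\le M\le N$. Let $Y_k$ be the supremum, over paths of energy at most $N$, of the $k$-th largest among the numbers $X_i(\gamma)$.

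A set of $k$ edges of such a path is determined by $k$ indices and by $2k$ successive displacements, whose total $\ell^1$-norm is at most $N$. There are therefore at most $(CN/k)^{2dk}$ such sets. Bound $Y_k^{sk}$ by the sum, over these sets, of the product of the $k$ variables $X^s$. Independence gives
\[
\norm{Y_k}_s\le\norm{Y_k}_{sk}\le x(CN/k)^{2d/s}\le x(CN/k)^{1/2}.
\]
Hence $\norm{\sum_{k\le M}Y_k}_s\le Cx\sqrt{NM}$. Divide by $N/2$ and sum over $N=2^jM$, $j\ge0$.
\end{proof}

\subsection{Fluctuations about the mean}\label{ss:var}

From now until the end of Section \ref{ss:end}, we suppose that \eqref{e:main} fails for every $\chi<1/2$. Then, for each $\chi\in[1/4,1/2)$, the locally bounded function
\[
f(\tau)=\norm{L[\tau]-c\tau}_\psi/\max(\tau,1)^\chi
\]
is unbounded. For large $S$, let $A=\sup_{\tau\le S}f(\tau)$ and choose $T\le S$ with $f(T)>A/2$. Then \eqref{H} holds. As $S\to\infty$ we have $A,T\to\infty$, and $\sigma(T)/T\to0$ by \eqref{e:lln}.

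We thus obtain a sequence of triples $(\chi,A,T)$, each satisfying \eqref{H}, along which
\begin{equation}\label{e:record}
\chi\uparrow\tfrac12,\qquad\sigma(T)/T\to0,\qquad\norm{L[T]-cT}_\psi>\tfrac12\sigma(T).
\end{equation}
Limits and the word ``eventually'' refer to this sequence. If $\ell\le T/2$ is a fixed fraction of $T$, then $\sigma(\ell)/\ell\to0$. So the preceding lemmas eventually apply at scale $\ell$, with constants that do not depend on the fraction.

\begin{proposition}\label{p:var}
With $\ell_0=T/2$, we have $\EE\big|L[\ell_0]-\EE L[\ell_0]\big|=o(\sigma(T))$.
\end{proposition}

\begin{proof}
Fix $\ep\in(0,1)$ and then a large integer $M$. We work at scale $\ell=\ell_0/M$, with $\sigma=\sigma(\ell)$ and $w=w(\ell)$. By \eqref{e:record},
\begin{equation}\label{e:scaling}
M\sigma^2/\sigma(\ell_0)^2=M^{1-2\chi}\to1.
\end{equation}

\emph{Step 1: the optimal path.} Put $L_0=L(0,\ell_0\one)$ and
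\[
F=\max\sum_{i=1}^ML(u_{i-1},u_i),
\]
where $u_0=0$, $u_M=\ell_0\one$, $u_i\in Q_i(a_i)$, and $|a_i-a_{i-1}|\le M$ for all $i$. Eventually all these edges are moderate. Let $\gamma=(a_i)$ be a maximizing path, selected measurably. Without the constraint on the steps, the maximum would be $L_0$; let $\gamma^*$ be a maximizing path for that problem.

The choice $u_i=i\ell\one$ and \eqref{e:ii} give
\begin{equation}\label{e:straight}
L_0\ge F\ge c\ell_0-\sigma\sum_i\xi_i(0,0).
\end{equation}
Let $Z$ be the supremum in Lemma \ref{l:animal} for $X=\xi^2$. Comparing \eqref{e:straight} with \eqref{e:i} and using Cauchy--Schwarz, we see that both $W=W(\gamma)$ and $W=W(\gamma^*)$ satisfy $c_2(W-M)\le2\sqrt{MZW}$. Hence $W\le CM(1+Z)$, and
\begin{equation}\label{e:energy}
\norm{W(\gamma)}_s+\norm{W(\gamma^*)}_s\le C_sM\qquad(s\ge1).
\end{equation}
Lemma \ref{l:animal} and H\"older's inequality now give
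\begin{equation}\label{e:sum}
\Big\lVert\sum_iX_i(\gamma)\Big\rVert_2\le CM\sup_{i,a,b}\norm{X_i(a,b)}_{4d}
\end{equation}
for any non-negative variables that are independent across slabs. No independence between $X$ and $\gamma$ is needed.

If $F\ne L_0$, then $W(\gamma^*)>M^2$, which has probability at most $CM^{-4}$. Also $\norm{L_0-F}_2\le CM\sigma$, by \eqref{H} and \eqref{e:straight}. Therefore
\begin{equation}\label{e:FL}
\norm{L_0-F}_1\le C\sigma/M.
\end{equation}

\emph{Step 2: blocks and types.} Put $\pi=\ep^{8d}$ and $K=\lceil1/\ep\rceil$. Choose $K_1$ such that $\PP(\xi>K_1^2)\le\pi$ for every edge. Let $\delta$ be given by Lemma \ref{l:cont}, with $\pi$ in place of $\ep$ and $R=K+d$. Finally put $K_2=\lceil(K+K_1)/\ep^2\rceil$. These numbers depend only on $d$ and $\ep$.

Tile $\RR^{d-1}$ by cubic cells of side $K_2$ with integer corners. A \emph{block} is the part of a slab whose transversal coordinate, divided by $w$, lies in a given cell. An edge $(i,a,b)$ is \emph{inner} if $|a-b|\le K$ and the ball of radius $K+K_1$ about $a$ lies in one cell. We then say that the edge belongs to the corresponding block of $S_i$.

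The path $\gamma$ has at most $W(\gamma)/K^2$ steps longer than $K$. If the tiling is shifted uniformly at random, a given ball of radius $K+K_1$ fails to lie in a cell with probability at most $C\ep^2$. We can therefore fix the tiling so that
\begin{equation}\label{e:inner}
\EE\,\#\{\text{edges of }\gamma\text{ that are not inner}\}\le C\ep^2M.
\end{equation}

Place in each box the same $\delta w$-net, of size depending only on $d$ and $\ep$. For a block $B$, let $L_B$ be defined like $L$, using only the points of $\eta$ in $B$. By \eqref{e:ii} and \eqref{e:curv}, there is $K_3=K_3(d,\ep)$ such that $|L(u,v)-c\ell|\le K_3\sigma$ for all pairs of any inner edge with $\xi\le K_1^2$.

The \emph{profile} of $B$ is a list with one entry for each pair $(u,v)$ of net points of each inner edge of $B$. The entry is
\[
\big\lfloor(L_B(u,v)-c\ell)/(\ep\sigma)\big\rfloor\quad\text{if }|L_B(u,v)-c\ell|\le K_3\sigma,
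\]
and a special symbol otherwise. The number of possible profiles is at most some $N_0=N_0(d,\ep)$. A profile is \emph{rare} if its probability is less than $\pi/N_0$. The type $\zeta_B$ is the profile of $B$ if this is not rare, and a fixed most likely profile otherwise. We use the same rule in all blocks. Every type has probability at least $1/\Lambda$, where
\[
\Lambda=N_0/\pi
\]
depends neither on $M$ nor on $T$. Only finitely many blocks will be relevant.

\emph{Step 3: the variance given the types.} Call an inner edge \emph{regular} if the following three conditions hold:
\begin{itemize}
\item $\xi\le K_1^2$;
\item $|L(u,v)-L(u',v')|\le\ep\sigma$ for any two of its pairs with $|u-u'|,|v-v'|\le\delta w$;
\item the profile of its block is not rare.
\end{itemize}
Eventually, each inner edge is regular with probability at least $1-3\pi$. The geodesics of a regular edge stay in its block $B$, so $L=L_B$ on its pairs.

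Let $\eta'$ be a conditionally independent copy of $\eta$ given $\zeta$, and use primes for quantities computed from $\eta'$. If an edge is regular for both $\eta$ and $\eta'$, the two profiles of its block agree. Consequently $|L(u,v)-L'(u,v)|\le3\ep\sigma$ for all its pairs. For any moderate edge, \eqref{e:ii} bounds this difference by $\sigma\tilde\xi$, where $\tilde\xi=\xi+\xi'$.

Let $F^{(i)}$ be the value of $F$ when $\eta$ is replaced by $\eta'$ in $S_i$. Keeping the points $u_j$ that are optimal for $\eta$, we get $F-F^{(i)}\le L(u_{i-1},u_i)-L'(u_{i-1},u_i)$. The slabs are independent given $\zeta$, so the Efron--Stein inequality yields
\begin{align*}
\EE\Var(F\mid\zeta)&\le\sum_i\EE(F-F^{(i)})_+^2\\
&\le\sigma^2\Big(9\ep^2M+\EE\sum_i\tilde\xi_i(\gamma)^2\big(J_i(\gamma)+J^*_i(\gamma)\big)\Big).
\end{align*}
Here $J$ indicates that the edge is not inner, and $J^*$ that it is inner and irregular for $\eta$ or $\eta'$.

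By \eqref{e:sum}, $\EE\sum_i\tilde\xi_i(\gamma)^4\le CM$. By Cauchy--Schwarz and \eqref{e:inner}, the terms with $J$ contribute at most $C\ep M$. So do the terms with $J^*$, by \eqref{e:sum} and the bound $\norm{\tilde\xi^2J^*}_{4d}\le C\pi^{1/(8d)}=C\ep$. Thus
\begin{equation}\label{e:fine}
\EE\Var(F\mid\zeta)\le C\ep M\sigma^2.
\end{equation}

\emph{Step 4: the influence of a block.} We now resample unconditionally. A superscript $B$ means that $\eta|_B$ is replaced by an independent copy. Fix an edge $(i,a,b)$ with $|a-b|\le M$. For a block $B\subset S_i$, let $r_B$ be the distance from its cell to the segment $[a,b]$, and let $g_B$ be the supremum of $(L-L^B)_+/\sigma$ over the pairs of the edge.

Resampling $B$ cannot decrease $L(u,v)$ if a geodesic avoids $B$. So Lemma \ref{l:edge} gives $g_B\le(\xi+\xi^B)1_{\{\xi\ge r_B^2\}}$, and therefore $\norm{g_B}_s\le C_s\exp(-r_B^2/C_s)$. It follows that
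\[
X_i(a,b)=\frac1{1+|a-b|}\sum_{B\subset S_i}(g_B+g_B^2)
\]
satisfies $\norm{X_i(a,b)}_s\le C_s$ for all $s$. Put $X_i(a,b)=0$ if $|a-b|>M$.

By exchangeability, $\norm{D_BF}_2^2=\EE(F-F^B)_+^2$ and $\norm{D_BF}_1\le2\EE(F-F^B)_+$. As in Step 3, $(F-F^B)_+$ is at most $\sigma g_B$, evaluated on the $i$-th edge of $\gamma$. Write $\rho_i=\sum_{B\subset S_i}\norm{D_BF}_1$. Using \eqref{e:energy}, and \eqref{e:sum} for $X^2$ and $X^8$, we obtain
\begin{align}
\sum_B\norm{D_BF}_2^2&\le C\sigma^2\,\EE\Big[W(\gamma)^{1/2}\Big(\sum_iX_i(\gamma)^2\Big)^{1/2}\Big]\le CM\sigma^2,\label{e:L2}\\
\sum_i\rho_i^2&\le C\sigma^2\,\EE\Big[W(\gamma)\Big(\sum_iX_i(\gamma)^8\Big)^{1/4}\Big]\le CM^{5/4}\sigma^2.\label{e:L1}
\end{align}

\emph{Step 5: restricted hypercontractivity.} Let $m=\lceil\sqrt M\rceil$. Consider the $m$ transversal translations $z=(jK_2w,0,\dots,0)$, $0\le j<m$, which permute the blocks of each slab. Let $F_z$ be the translate of $F$ by $z$. Let $\bar F$ be the average of the $F_z$, and put $\tilde F=\EE[\bar F\mid\zeta]$. By convexity, \eqref{e:fine} and \eqref{e:L2} also hold for $\bar F$.

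For $B\subset S_i$ we have
\[
\norm{D_B\bar F}_1\le\frac1m\sum_z\norm{D_{B-z}F}_1\le\frac{\rho_i}m,
\]
and the sum of these norms over $B\subset S_i$ is at most $\rho_i$. Since $D_B\tilde F=\EE[D_B\bar F\mid\zeta]$, it follows from \eqref{e:L2} and \eqref{e:L1} that
\[
\sum_B\norm{D_B\tilde F}_2^2\le CM\sigma^2,\qquad\sum_B\norm{D_B\tilde F}_1^2\le CM^{3/4}\sigma^2.
\]
Each $|D_B\tilde F|$ is a function of finitely many types, so it belongs to $\cC_\Lambda$. Theorem \ref{t:tal} applies, and gives
\begin{equation}\label{e:varbar}
\Var(\bar F)=\EE\Var(\bar F\mid\zeta)+\Var(\tilde F)\le C\Big(\ep+\frac{\Lambda^2}{\log M}\Big)M\sigma^2.
\end{equation}

It remains to compare $\bar F$ with $L_0$. Let $L_z=L(z,z+\ell_0\one)$. Since $w(\ell_0)\ge M^{5/8}w$, we have $|z|\le K_2M^{-1/8}w(\ell_0)$. If $M$ is large in terms of $\ep$, Lemma \ref{l:cont} at scale $\ell_0$ shows that eventually $|L_z-L_0|\le\ep^2\sigma(\ell_0)$ with probability at least $1-\ep^2$. Together with \eqref{H}, this gives $\norm{L_z-L_0}_1\le C\ep\sigma(\ell_0)$. By \eqref{e:FL}, then, $\norm{\bar F-L_0}_1\le C(\ep+1/M)\sigma(\ell_0)$. In view of \eqref{e:varbar} and \eqref{e:scaling},
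\[
\limsup\frac{\EE|L_0-\EE L_0|}{\sigma(\ell_0)}\le C\Big(\sqrt\ep+\frac1M+\frac\Lambda{\sqrt{\log M}}\Big).
\]
Let $M\to\infty$ and then $\ep\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}\label{ss:end}

We first replace the mean by $cT$.

\begin{proposition}\label{p:mean}
We have $(L[T]-cT)/\sigma(T)\to0$ in probability.
\end{proposition}

\begin{proof}
Work at scale $\ell=T/2$, with $\sigma=\sigma(\ell)$. Put $\Delta=(c\ell-\EE L[\ell])/\sigma\in[0,1]$. Let $U_i(a,b)$ be the supremum of $(L(u,v)-c\ell)/\sigma$ over the pairs of the edge $(i,a,b)$.

Fix a large $R$, and suppose that $|a-b|<R$. For each pair, $L(u,v)$ is stochastically dominated by $L[\ell]$, by Fact \ref{f:basic}(a). Lemma \ref{l:cont} reduces the supremum, up to an arbitrarily small error, to a maximum over a bounded number of pairs. So Proposition \ref{p:var} shows that $(U_i(a,b)+\Delta)_+\to0$ in probability. This variable is at most $\xi+1$, so the convergence also holds in $L^{4d}$. By stationarity it is uniform over these edges.

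Put $\kappa=R^{-3}\le c_2/2$ and
\[
X_i(a,b)=\big(U_i(a,b)+\Delta+\kappa|a-b|^2-\kappa R^2\big)_+.
\]
If $|a-b|<R$, then $X\le(U+\Delta)_+$. Otherwise $X\le(\xi+1-c_2R^2/2)_+$, by \eqref{e:i}. Hence all the norms $\norm{X_i(a,b)}_{4d}$ are at most $Ce^{-R^2/C}+o(1)$. By Lemma \ref{l:animal}, outside an event of probability $CR^3e^{-R^2/C}+o(1)$, every path $\gamma$ of length $N$ satisfies $\sum_iX_i(\gamma)\le\kappa W(\gamma)$, and therefore
\[
\sum_{i=1}^NU_i(\gamma)\le N(\kappa+\kappa R^2-\Delta)\le N(2/R-\Delta).
\]
Cutting a geodesic at the times $i\ell$, we conclude that, uniformly in $N$,
\begin{equation}\label{e:alex}
\PP\big(L[N\ell]-cN\ell>N\sigma(2/R-\Delta)\big)\le CR^3e^{-R^2/C}+o(1).
\end{equation}

For large $R$, the right side is eventually less than $1/2$. Let $N\to\infty$ with $\ell$ fixed. Since $L[N\ell]/(N\ell)\to c$ in probability, we must have $\Delta\le2/R$. As $R$ is arbitrary, $\Delta\to0$.

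Now \eqref{e:alex} with $N=2$ shows that $(L[T]-cT)_+/\sigma\to0$ in probability. The negative part tends to zero as well, by Proposition \ref{p:var} and $\Delta\to0$, because $L[T]$ dominates a sum of two copies of $L[\ell]$.
\end{proof}

We finish by upgrading this to convergence in $\psi$-norm. Fix an integer $N\ge2$ with $N^{1/4}\ge4C_1$, and work at scale $\ell=T/N$. Then $C_1\sigma\le\sigma(T)/4$. Summing over paths, and using \eqref{e:i} and the independence of the slabs, we get
\[
\EE\exp\Big(\frac{L[T]-cT}{C_1\sigma}\Big)\le\Big(2\sum_{a\in\ZZ^{d-1}}e^{-c_2|a|^2/C_1}\Big)^N\le C.
\]
As in \eqref{e:straight}, $cT-L[T]\le\sigma\sum_{i\le N}\xi_i(0,0)$, so the opposite exponential moment is at most $2^N$. Thus $\EE\exp(4|L[T]-cT|/\sigma(T))$ is bounded. By Proposition \ref{p:mean} and uniform integrability,
\[
\EE\exp\big(2|L[T]-cT|/\sigma(T)\big)\to1.
\]
Eventually, then, $\norm{L[T]-cT}_\psi\le\sigma(T)/2$. This contradicts \eqref{e:record} and proves \eqref{e:main}.

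To deduce \eqref{e:main2}, build all the $H_k$ from one sequence of points, so that $H_k$ is non-decreasing in $k$. Then $L[n^{1/d}]$ has the law of $H_\nu$, where $\nu$ is an independent Poisson variable of mean $n$. Since $n$ is a median of $\nu$, each tail of $H_n$ is at most twice the corresponding tail of $H_\nu$. \qed

\section{A transversal estimate}\label{s:trans}

Let $V_\tau$ be the largest distance from the diagonal reached by any geodesic from $0$ to $\tau\one$. For $d=2$, Johansson \cite{J} showed that $V_\tau$ has exponent $2/3$. In general, the curvature argument of Newman and Piza \cite{NP} turns fluctuations of order $\tau^{1/2}$ into the upper bound $3/4$. Theorem \ref{t:main} lowers this exponent in every dimension.

\begin{theorem}
For every $d\ge2$ there are $\omega<3/4$ and $C<\infty$ such that, for all $\tau\ge1$ and $u\ge0$,
\[
\PP(V_\tau>u\tau^\omega)\le Ce^{-u^2/C}.
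\]
\end{theorem}

\begin{proof}
We may take $\chi\ge1/4$ in Theorem \ref{t:main}. Then \eqref{H} holds for all $T$ with one constant $A$, and every sufficiently large $\tau$ is admissible. Lemma \ref{l:edge}, with $\ell=\tau$ and $a=b=0$, gives $V_\tau\le(A\tau^{1+\chi}\xi)^{1/2}$ with $\norm\xi_\psi\le C_1$. This proves the claim with $\omega=(1+\chi)/2$. For bounded $\tau$, use $V_\tau\le\sqrt d\,\tau$.
\end{proof}

\end{document}
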